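\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{teo}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\numberwithin{equation}{section}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\1}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{\Large A liquid--vapour critical point for continuous particles\\ with a radial pair potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every dimension $d\ge2$ we construct a stable and tempered radial pair potential whose fluid has a critical point. The potential has a hard core and an attractive tail which decays like an arbitrarily large inverse power. Just above the critical temperature the Gibbs measure is unique and correlations decay as fast as the potential. As the critical point is approached the correlation length diverges. In $d=2$, where the tail may be $r^{-6}$, the compressibility diverges as well. At a lower temperature the density jumps. The proof rests on an exact representation of the fluid as a monotone lattice spin system, and uses no symmetry between the phases.
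\end{abstract}

\section{Introduction}

The Mayer series describes a classical gas at small activity. Penrose and Ruelle proved its convergence for stable and tempered pair potentials (see \cite{Ru}), and Procacci and Yuhjtman \cite{PY} obtained a much larger disk of convergence. For repulsive potentials the known one-phase region now extends well beyond that disk \cite{MP,GJ}. These results approach from one side the question which motivated Mayer's theory: how does the one-phase region end? The expected answer goes back to Andrews and van der Waals. At low temperature the gas condenses discontinuously, at high temperature gas and liquid are a single phase, and in between there is a critical point, near which density fluctuations become long ranged.

Rigorous work in the continuum has concentrated on the discontinuous transition. Lebowitz and Penrose \cite{LP} derived the van der Waals diagram in the limit of infinite interaction range. Ruelle \cite{Ru71} proved coexistence in the model of Widom and Rowlinson \cite{WR}, which has two symmetric species or, equivalently, one species with many-body forces. Lebowitz, Mazel and Presutti \cite{LMP} removed the symmetry, using a four-body repulsion. More recently, He, Jauslin, Lebowitz and Peled \cite{HJLP} treated a pair interaction tied to a fixed grid of boxes, and Dereudre and Renaud-Chan \cite{DR} treated saturated interactions. In \cite{OA} radial pair potentials in $\R^3$ with a first-order transition are constructed, with the decay bound $r^{-3-1/32}$.

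To our knowledge, a critical point has not been shown to exist for any system of identical particles in $\R^d$ with a short-range radial pair potential. Such a point cannot be reached by a convergent expansion. For the Ising model one uses correlation inequalities instead, such as Simon's \cite{Si}. These need ferromagnetic couplings and spin-flip symmetry. A fluid has neither, since stability forces a repulsion and nothing exchanges liquid and vapour.

In this paper we prove that such critical points exist. There are three ingredients. The first is that a strongly mixing hard-core gas with a suitable weak attractive tail is \emph{exactly} equivalent to a lattice spin system satisfying the FKG condition, although the particles themselves do not satisfy it. The second is a substitute for Simon's inequality which needs only monotonicity. The third is a reference gas which is strongly mixing, yet so compressible that a weak tail makes it condense. Our reference potential is built for this purpose and is not a realistic one.

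The paper is organized as follows. In Section 2 we describe the model, recall the result of \cite{PY} (Theorem 0), and state our main result (Theorem \ref{teo1}) together with the monotone representation (Proposition \ref{pro1}). Section 3 contains the proof of Proposition \ref{pro1} and Section 4 that of Theorem \ref{teo1}. In Section 5 we compare with earlier results and list what remains open.

\section{Model and Results}

\subsection{Model}

Let $d\ge2$ and let $V:\R^d\to\R\cup\{+\infty\}$ be radial, bounded below, equal to $+\infty$ near the origin, and $O(|x|^{-s})$ at infinity, with $s>2d$. Such a potential is tempered, and it is stable with some stability constant $B$. At inverse temperature $\beta$ and activity $\lambda$ the partition function is
$$
\Xi_\Lambda=\sum_{n\ge0}\frac{\lambda^n}{n!}\int_{\Lambda^n}e^{-\beta\sum_{i<j}V(x_i-x_j)}\,dx_1\cdots dx_n ,
$$
and we call $\lim|\Lambda|^{-1}\log\Xi_\Lambda$ the pressure. Gibbs measures are characterized by the Georgii--Nguyen--Zessin (GNZ) equation
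$$
\E\sum_{x\in\omega}F(x,\omega\setminus x)=\E\int c(x,\omega)F(x,\omega)\,dx,
\qquad c(x,\omega)=\lambda e^{-\beta\sum_{y\in\omega}V(x-y)} .
$$
The conditional intensity $c$ is bounded because of the hard core. When the Gibbs measure is unique, the density and the truncated pair correlation are
$$
\rho=\E\,c(0),\qquad \Gamma(x)=e^{-\beta V(x)}\,\E[c(0)c(x)]-\rho^2 .
$$
The compressibility (up to the factor $\beta/\rho^2$) and the correlation length of order $k$ are
$$
\chi=\lambda\frac{\partial\rho}{\partial\lambda},\qquad
\xi_k=\left(\frac{\int|x|^k|\Gamma(x)|\,dx}{\int|\Gamma(x)|\,dx}\right)^{1/k}.
$$

\begin{defi}[One-phase point]
We say that $(\beta,\lambda)$ is a one-phase point if the Gibbs measure is unique there and at nearby activities, $\Gamma(x)=O(|x|^{-s})$, and $\chi=\rho+\int\Gamma<\infty$.
\end{defi}

\noindent{\bf Theorem 0 (Procacci, Yuhjtman \cite{PY})}
{\it The Mayer series converges absolutely, uniformly in $\Lambda$, for
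$|\lambda|<\big[e^{\beta B+1}\int(1-e^{-\beta|V|})\big]^{-1}$.}

\medskip
All activities below a threshold give one-phase points, and the threshold depends only on upper bounds for $c/\lambda$ and $\int|e^{-\beta V}-1|$. Uniqueness follows from the Kirkwood--Salzburg equations \cite{Ru}. The decay of $\Gamma$ follows from the tree-graph inequality behind Theorem 0, because a tree on $n$ points containing $0$ and $x$ has an edge of length at least $|x|/n$.

\subsection{Results}

\begin{teo}\label{teo1}
Let $k=2$ if $d=2$ and $k=4d^2$ if $d\ge3$, and let $s>k+d$. There are a radial potential $V$ as above, with $V(x)\asymp-|x|^{-s}$ at infinity, and numbers $\beta_0<\beta_c<\beta_1$ and $0<\lambda_c<\lambda_1$, with the following properties.
\begin{itemize}
\item[(i)] All points of $[\beta_0,\beta_c)\times(0,\lambda_1]$ and of $[\beta_0,\beta_1]\times\{\lambda_1\}$ are one-phase points.
\item[(ii)] There are activities $\lambda(\beta)\to\lambda_c$ such that $\xi_k(\beta,\lambda(\beta))\to\infty$ as $\beta\uparrow\beta_c$. If $d=2$, then also $\chi(\beta,\lambda(\beta))\to\infty$.
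\item[(iii)] For every $\beta\le\beta_1$ close to $\beta_1$ there is an activity in $(0,\lambda_1)$ at which the density jumps, that is, the pressure is not differentiable in $\lambda$.
\end{itemize}
\end{teo}

\noindent{\bf Remark 1}. The divergence in (ii) takes place inside the one-phase region, which is what distinguishes a critical point from an ordinary first-order transition. By (i), one can pass from the dilute gas to the dense fluid at $\beta_1$ through one-phase points, going around $(\beta_c,\lambda_c)$.

\medskip
\noindent{\bf Remark 2}. The potential is fixed and does not depend on $\beta$; no limit of infinite range is taken. Its tail has a finite second moment, so it is of short range in the sense of the theory of critical phenomena. In $d=2$ one may take $s=6$.

\medskip
To state the main tool, fix a smooth radial $K$ with $\int K=1$, $K\asymp(1+|x|)^{-s}$, $|\nabla K|\le CK$, and Fourier transform supported in $\{|p|<\pi\}$. For instance, normalize $(1+|x|^2)^{-s/2}*\varphi^2$, where $\varphi\neq0$ is a real radial Schwartz function with spectrum in the unit ball. Put $J=K*K\asymp K$. By Poisson summation,
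\begin{equation}\label{poisson}
\sum_{i\in\Z^d}K(x-i)=\sum_{i\in\Z^d}J(i)=1,\qquad \sum_{i\in\Z^d}K(x-i)K(y-i)=J(x-y).
\end{equation}
For $\psi:\Z^d\to\R$ write $K\psi(x)=\sum_iK(x-i)\psi_i$. Our potential has the form
\begin{equation}\label{V}
V(x)=V_0(x)-\epsilon\, m^{-2}\gamma^dJ(\gamma x),
\end{equation}
where $V_0$ is radial, bounded below, of finite range and has a hard core. We put
$$
\N=\gamma^{-d},\qquad \alpha=\beta\epsilon,\qquad S_i(\omega)=\frac1m\sum_{x\in\omega}K(\gamma x-i),
$$
and, for a constant $z>0$, we replace $\lambda$ by the parameter $h$ defined by
\begin{equation}\label{h}
\lambda=z\exp\Big(\frac hm+\frac{\alpha\gamma^dJ(0)}{2m^2}\Big).
\end{equation}

\begin{pro}\label{pro1}
There are positive constants $A,\epsilon,z,C_*$, a number $h_*\in(0,2)$ and a smooth function $p_*$ on $[-3,A+7]$ with $p_*''>0$, such that
$$
U(a)=\frac{a^2}{2\epsilon}-p_*(h_*+a)
$$
is non-negative on $I=[-1,A]$ and has exactly two zeros $a_-<a_+$ there, both in $(0,1)$ and with $U''(a_\pm)>0$, and such that the following holds.

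For every $\eta>0$ there are $V_0$, $m$ and $1=\beta_0<\beta_1\le1+\eta$ such that, for any $h_0<0$, all small enough $\gamma$ and all $\beta\in[\beta_0,\beta_1]$, there are probability measures $\nu_\psi$ on particle configurations, indexed by $\psi\in[h_0-2,A+7]^{\Z^d}$, with the properties below. Here $\sigma_i(\psi)=\nu_\psi(S_i)$.
\begin{itemize}
\item[(a)] For $h\in[h_0,6]$, the Gibbs measures of (\ref{V}) are exactly the mixtures $\int\mu(d\phi)\,\nu_{\phi+h}$, where $\mu$ is a Gibbs measure on $I^{\Z^d}$ for the formal density $e^W$ given by
\begin{equation}\label{W}
\partial_iW(\phi)=\sigma_i(\phi+h)-\N\phi_i/\alpha .
\end{equation}
\item[(b)] $c\,J(i-j)\le\N^{-1}\partial_j\sigma_i\le C_*J(i-j)$ for all $i,j$, with some $c>0$.
\item[(c)] $\partial_j\sigma_i\le\frac{2\N}{3\alpha}J(i-j)$ if $\beta$ is close to $\beta_0$, or if $\psi\ge4$ everywhere, or if $\psi\le-4$ everywhere.
\item[(d)] $\big|\N^{-1}\sigma_i(\psi)-\int K(x-i)\,p_*'(K\psi(x))\,dx\big|\le\eta$ if $\beta$ is close to $\beta_1$ and $\psi\ge-3$.
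\end{itemize}
\end{pro}

The lower bound in (b) is the FKG condition for the spin system.

\section{Proof of Proposition \ref{pro1}}

We first study an auxiliary mixture of two species, then realize it with identical particles, and finally add the tail.

\subsection{A nearly critical mixture}

In this subsection $C$ and $c$ depend only on $d$ unless stated otherwise. For a large constant $C_0$, fixed below, and a small $v>0$, put
$$
z=e(1-C_0v),\qquad \epsilon=3C_0v,\qquad A=2^{d+2}C_0+1,\qquad Z=e^{A+7}.
$$
We take $v$ small depending on $Z$; in particular $Z^2\sqrt v\le1$. Constants $C_Z$ may depend on $Z$ but not on $v$. Let $r_0<r_1$ be the radii of the balls of volume $v$ and $\sqrt v$. Let $\kappa(x)=\ell^{-d}\kappa_1(x/\ell)$, where $\kappa_1$ is a smooth radial probability density of compact support. The range $\ell$ is large depending on $v$, and $o(1)$ refers to $\ell\to\infty$.

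The mixture has species $1$ and $2$ and a parameter $t\in[0,1]$. Its Boltzmann factors at distance $r$ are
$$
1-g_{11}=\1_{r>r_0},\qquad 1-g_{12}=\1_{r>r_0}(1-\kappa),\qquad
1-g_{22}=\1_{r>r_0}\,e^{-(1-t)\1_{r<r_1}} .
$$
This is a soft Widom--Rowlinson mixture with a small hard core. The activities are measurable functions $\lambda_1\le z$ and $\lambda_2\le Z$, on a bounded region or on a large torus. Let $c_i$ be the conditional intensities, and let $D^i_xF$ be the increment of $F$ when a particle of species $i$ is added at $x$.

\begin{lem}\label{gap}
For all such activities,
$$
\Var F\le \frac Cv\sum_{i=1,2}\E\int c_i(x)(D_x^iF)^2dx .
$$
If $t=0$, then $C/v$ can be replaced by $C/\sqrt v$.
\end{lem}

\begin{proof}
{\it Step 1.} We use the Bochner argument of \cite{BCDP,KKO}. Suppose that a hard-core process in a bounded region has a conditional intensity with $c(y,\omega\cup x)=c(y,\omega)R(x,y,\omega)$, where $R$ is symmetric, and that
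\begin{equation}\label{q}
c(x)\int|R(x,y)-1|\,dy\le q<1\qquad\hbox{for all }x,\omega .
\end{equation}
Let $\mathcal L$ be the generator with birth rate $c$ and death rate $1$, and let $\mathcal L^x$ be the same generator with a particle frozen at $x$. Then
$$
D_x(-\mathcal LF)=D_xF-\mathcal L^xD_xF-\int c(y)(R(x,y)-1)D_yF\,dy .
$$
Multiply by $c(x)D_xF$ and integrate. Since $\mathcal L^x$ is reversible for the measure weighted by $c(x)$, we get $\E(\mathcal LF)^2\ge(1-q)\,\E\int c(D_xF)^2$. Hence $\Var F\le(1-q)^{-1}\E\int c(D_xF)^2$.

Given the configuration $\omega$ of species $1$, species $2$ satisfies (\ref{q}) with $q=Z\sqrt v\le1/2$.

{\it Step 2.} We verify (\ref{q}) for the marginal law of $\omega$. Given $\omega$, species $2$ has some activity $\zeta\le Z$. Put $\bar\zeta=g_{22}*\zeta\le Z\sqrt v$. Let $\M_n$ be the signed measure on tuples $X=(x_1,\dots,x_n)$ with density $\frac1{n!}\Phi^T(X)\prod\zeta(x_l)$, where $\Phi^T$ is the Ursell function of species $2$, and let $\M=\sum_n\M_n$. The $x_1$-marginal of $\M_2$ is $-\zeta\bar\zeta/2$. By Penrose's tree-graph inequality \cite{Pe}, that of $|\M_n|$ is at most $e^n\zeta\bar\zeta(Z\sqrt v)^{n-2}$ for $n\ge2$. So the marginal of $\sum_nn^j\M_n$ is
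\begin{equation}\label{marg}
\zeta_j=\zeta\big[1-j\bar\zeta\,(1+O(Z\sqrt v))\big],\qquad j=1,2 .
\end{equation}
Put $G_x(X)=1-\prod_l(1-g_{12}(x-x_l))$. The Mayer series gives, for the marginal of $\omega$,
$$
c(x)\le ze^{-Y},\quad Y=\int G_x\,d\M\ge0,\qquad
R(x,y)=\1_{|x-y|>r_0}e^{T},\quad T=\int G_xG_y\,d\M .
$$
Let $H_x(X)$ indicate that some $x_l$ is within $r_0$ of $x$. Then $G_x=H_x+n\kappa(x-x_1)$, up to an error bounded by a function of $x-x_1$ whose $L^1$ and $L^\infty$ norms are at most $n^Co(1)$. Let $\zeta^*\le Zv$ be the integral of $\zeta$ over the ball of radius $r_0$ around $x$. Using $Z^2\sqrt v\le1$ we find
$$
Y=\kappa*\zeta_1(x)+\zeta^*+O(v),\qquad
\int|T|\,dy\le\kappa*\zeta_2(x)+Cv\,\kappa*\zeta(x)+\zeta^*+Cv .
$$
In the last bound the first term comes from the product of the two $\kappa$'s, the second from $n\kappa(x-x_1)H_y$, and the rest from $H_xG_y$. Moreover $|T|\le\int H_xH_y\,d|\M|+o(1)\le1$, and the $y$-integral of $\int H_xH_y\,d|\M|$ is at most $CZv^2$. Hence $\int T^2dy\le Cv$. By (\ref{marg}),
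$$
c(x)\int|R-1|\,dy\le ze^{-Y}\Big[Y-\tfrac12\kappa*(\zeta\bar\zeta)(x)+Cv(1+Y)\Big].
$$
Since $zYe^{-Y}\le1-C_0v$, we obtain (\ref{q}) with $q=1-v$ if $C_0$ is large.

If $t=0$, then $g_{22}\ge\frac12\1_{r<r_1}$. Partitioning space into cubes of diameter $r_1$ and using Cauchy--Schwarz gives $\kappa*(\zeta\bar\zeta)\ge c\sqrt v\,(\kappa*\zeta)^2-o(1)$. So the bracket is at most $Y(1-c\sqrt v)$ when $Y\ge1/2$, while $zYe^{-Y}<0.9$ when $Y<1/2$. Thus $q=1-c\sqrt v$ works.

{\it Step 3.} Let $\bar F=\E[F|\omega]$. Then $c=\E[c_1|\omega]$ and
$$
c(x)D_x\bar F=\E[c_1(x)D^1_xF\,|\,\omega]+\Cov(F,c_1(x)\,|\,\omega).
$$
Given $\omega$, the variables $c_1(x)/\sqrt{c(x)}$ have covariance kernel $\sqrt{c(x)c(y)}(e^T-1)$. By the estimate of Step 2 this kernel has norm at most $1$ on $L^2$. Therefore
$$
\int c\,(D_x\bar F)^2dx\le2\,\E\Big[\int c_1(D^1_xF)^2dx\,\Big|\,\omega\Big]+2\Var(F|\omega).
$$
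Now apply Step 1 to both terms of $\Var F=\E\Var(F|\omega)+\Var\bar F$.
\end{proof}

Partition $\R^d$ into cubic \emph{cells} whose side exceeds both $\ell$ and twice the interaction range. Let $p$ be the pressure of the mixture at constant activities $z_1\le z$ and $z_2=e^u\le Z$. Primes denote derivatives in $u$.

\begin{lem}\label{mix}
\begin{itemize}
\item[(a)] If the activities are changed independently in two sets of cells $\Delta,\Delta'$ at distance $r$, the mixed second difference of $\log\Xi$ is at most $C|\Delta||\Delta'|e^{-cr}$ in absolute value. Here $C,c$ may depend on $v$ and $\ell$.
\item[(b)] $p''\le CZ/v$. If $t=0$ or $|u|\ge4$, then $\epsilon p''\le1/4$.
\item[(c)] For $t=1$ and $z_1=z$, we have $p'\to p_*'$ uniformly on $[-3,A+7]$ as $\ell\to\infty$, where $p_*$ has the properties stated in Proposition \ref{pro1}.
\end{itemize}
\end{lem}

\begin{proof}
(a) Lemma \ref{gap} is a spectral gap for a birth and death process with bounded rates and finite range. Up to time $cr$, information travels a distance $r/2$ only with probability $Ce^{-cr}$. So, by the usual argument, two functions bounded by $1$ and depending on single cells at distance $r$ have covariance at most $Ce^{-cr}$. Setting the activities to zero in a cell multiplies $\Xi$ by the probability that the cell is empty, which is bounded below. This proves (a) for single cells, and the general case follows by telescoping.

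(b) Let $N_i$ be the particle numbers on a large torus $\Lambda$ and $\rho_i$ the densities. By (a), $p'=\lim\rho_2$ and $p''=\lim\Var N_2/|\Lambda|$. Lemma \ref{gap} gives $p''\le CZ/v$, and $p''\le CZ/\sqrt v$ if $t=0$. It also shows that the $\kappa$-averages of either species, and $\kappa*c_i$, have variance $O(\ell^{-d})$. Hence
$$
\rho_i=\E c_i=z_ie^{-\rho_{3-i}}+O(Z^2\sqrt v)+o(1).
$$
If $u\ge4$ this gives $\rho_2\ge3$ and then $\rho_1\rho_2\le1/2$. If $u\le-4$, then $\rho_1\rho_2\le e^{-3}$.

Adding a particle changes $\int c_2+\rho_2N_1$ by $O(Z\sqrt v)+o(1)$ in $L^2$. By Lemma \ref{gap} this variable has variance at most $C_Z|\Lambda|$. By the GNZ equation, so has $N_2-\int c_2$. Thus $\Var(N_2+\rho_2N_1)\le C_Z|\Lambda|$, and likewise for $N_1+\rho_1N_2$. Eliminating $N_1$ gives $(1-\rho_1\rho_2)^2p''\le C_Z$. This proves (b) for small $v$.

(c) By the same concentration, every local limit as $\ell\to\infty$ solves the GNZ equation of two-coloured hard spheres with activities $z_ie^{-\rho_{3-i}}$. These are in the regime of the virial series, so
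$$
\log\rho_i+\rho_{3-i}+g\big(v(\rho_1+\rho_2)\big)=\log z_i,\qquad i=1,2,
$$
where $g$ is analytic near $0$, vanishes at $0$ and depends only on $d$. Solving the first equation for $\rho_1$, we find for $\rho=\rho_2\le Z$
$$
u(\rho)=\log\rho+ze^{-\rho}+O(v(1+\rho)),
$$
and the first three derivatives of the remainder are at most $Cv$ in absolute value. The function $1/\rho-e^{1-\rho}$ is positive except for a non-degenerate double zero at $\rho=1$. So, for $C_0$ large and $v$ small, $u'>0$ everywhere, $u'(1)<\epsilon$, and $\{u'\le\epsilon\}$ is a short interval around $1$ on which $u'$ is strictly convex.

Let $p_*'$ be the inverse function of $u(\rho)$. Then $p'\to p'_*$, uniformly by monotonicity. The function $u-\epsilon p_*'(u)$ increases, decreases and increases again, so Maxwell's rule gives an $h_*$ for which $U$ has exactly two global minima, both non-degenerate. As $v\to0$ we have $h_*\to1$ and $a_\pm=\epsilon p_*'(h_*+a_\pm)\to0$. Finally, choose the additive constant in $p_*$ so that $\min U=0$.
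\end{proof}

From now on $v$ is fixed, and $\ell$ is fixed so large that the error in Lemma \ref{mix}(c) is less than $\eta/2$.

\subsection{Realization with identical particles}

Species $1$ will consist of single particles and species $2$ of tiny clusters of $m$ particles. For $\Theta>1$, let $n!\,w_n$ be the volume of the set of $(x_2,\dots,x_n)$ for which all distances among $0,x_2,\dots,x_n$ lie in $(1,\Theta)$, with $w_1=1$. Let $m$ be the largest $n$ with $w_n>0$. It tends to infinity with $\Theta$. With $\{\cdot\}$ the fractional part, define
$$
V_0(r)=\begin{cases}+\infty& r\le b\ \hbox{ or }\ \Theta b\le r\le r_0,\\
-E& b<r<\Theta b,\\
V_1(r)+V_2(r)& r>r_0,\end{cases}
$$
where
$$
V_1(r)=\frac{\1_{\{r/\delta\}<\kappa(r)}}{\sqrt m}+\frac{\log(1-\kappa(r))}{m^2},\qquad
V_2(r)=\begin{cases}0&r\ge r_1,\\ -E'& r<r_1,\ \{r/\delta'\}<e^{-E'-1/m^2},\\ +\infty&\hbox{otherwise.}\end{cases}
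$$
The depth $E$ is fixed by $w_mz^mb^{d(m-1)}e^{Em(m-1)/2}=1$. We take the activity $ze^{u/m}$, with $u\le A+7$, and
$$
\beta=1+\frac t{E'm^2},\qquad t\in[0,1].
$$
This defines $\beta_0$ and $\beta_1$. In this subsection ``the limit'' means the iterated limit in which first $\delta'\to0$, then $E'\to\infty$, then $b\to0$, then $\delta\to0$, and last $\Theta\to\infty$. In the end all five parameters are fixed at finite values.

Since $2\Theta b<r_0$, a configuration of finite energy splits into \emph{clusters} of at most $m$ particles. Each has diameter less than $\Theta b$, and different clusters are more than $r_0$ apart. We assign each cluster to the cell containing its barycentre. By a packing bound a cell contains at most $\frac76\,2^d/v$ clusters per unit volume, hence at most
\begin{equation}\label{pack}
m(A-2)/\epsilon\quad\hbox{particles per unit volume.}
\end{equation}

\begin{lem}\label{osc}
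Let $y_1,\dots,y_p$ be distinct points and let $x=(x_1,\dots,x_n)$ have an absolutely continuous law. As $\delta\to0$, the variables $\{|x_i-x_j|/\delta\}$, $i<j$, and $\{|x_i-y_j|/\delta\}$ converge in law, jointly with $x$, to independent uniform variables which are independent of $x$. The convergence is locally uniform in $(y_j)$.
\end{lem}

\begin{proof}
Let $\Psi(x)$ be an integer combination of these distances in which, say, the distance from $x_1$ to another point $y$ has a non-zero coefficient. As a function of $x_1$, the gradient $\nabla_{x_1}\Psi$ is real analytic on the complement of the other points, which is connected because $d\ge2$. It has no limit at $y$, so it is not identically zero, and thus it vanishes only on a null set. Cutting out a neighbourhood of the zeros and singularities and integrating by parts gives $\int f e^{2\pi i\Psi/\delta}dx\to0$ for $f\in L^1$, locally uniformly in $(y_j)$. This is Weyl's criterion.
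\end{proof}

Let $\Xi^0_\Delta(\tau)$ be the partition function for $V_0$ of the clusters in a finite set of cells $\Delta$, given a configuration $\tau$ of clusters outside $\Delta$ which respects the hard constraints.

\begin{lem}\label{emu}
There are activities $\lambda^\tau_1\le z$, $\lambda^\tau_2\le Z$ on $\Delta$, which in each cell depend only on $\tau$ in the adjacent cells, such that $\Xi^0_\Delta(\tau)-\Xi_\Delta(\lambda^\tau)\to0$ in the limit, uniformly in $\tau,t,u$. For empty $\tau$ they are $z_1=z\min(1,e^{u/m})$ and $z_2=e^u$, and the first two moments of (number of particles)$/m$ approach those of $N_2$.
\end{lem}

\begin{proof}
Only boundedly many clusters are involved, so we can take the limits under the integrals. They are uniform in $\tau$ by compactness.

As $\delta'\to0$, Lemma \ref{osc} replaces $e^{-\beta V_2}$ on $(r_0,r_1)$ by its average $e^{-(1-t)/m^2}$. As $E'\to\infty$, we get $\beta\to1$ in all the other factors. As $b\to0$, clusters become points. Those of size $n$ have activity $w_n(ze^{u/m})^nb^{d(n-1)}e^{En(n-1)/2}$. This equals $ze^{u/m}$ for $n=1$ and $e^u$ for $n=m$, and it is $O(b^{d(n-1)(1-n/m)})\to0$ otherwise.

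As $\delta\to0$, Lemma \ref{osc} shows that clusters of sizes $n,n'$ at distance $r>r_0$ have Boltzmann factor $M(nn')$, where
$$
M(j)=(1-\kappa)^{-j/m^2}\big(1-\kappa+\kappa e^{-j/\sqrt m}\big)\,e^{-j(1-t)m^{-2}\1_{r<r_1}} .
$$
As $m\to\infty$, the values $M(1)$, $M(m)$, $M(m^2)$ tend to $1-g_{11}$, $1-g_{12}$, $1-g_{22}$. The clusters of $\tau$ may have any size, but $M$ is convex with $M(0)=1$, so $M(j)\le1+o(1)$ for all $j\le m^2$. We obtain $\lambda_i^\tau$ by multiplying $z_i$ by $\min(1,M)$ for each cluster of $\tau$.
\end{proof}

We use the block version of Dobrushin's comparison theorem (\cite[Theorem 2.4 and Corollary 2.8]{RH}, after \cite{DS}) in the following form. Consider the Gibbs kernels of all cubes $\Lambda$ of $L^d$ cells. Suppose that for boundary conditions differing only at a cell $y$ they can be coupled so that they disagree at $x$ with probability at most $k_\Lambda(x,y)$, and that
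\begin{equation}\label{DS}
L^{-d}\sum_{\Lambda\ni x}k_\Lambda(x,y)\le \mathsf k(x-y),\qquad \sum_x\mathsf k(x)\le\tfrac12,\qquad \mathsf k(x)\le C(1+|x|)^{-s}.
\end{equation}
Then the Gibbs measure $\nu$ is unique. Moreover, let $\nu'$ have kernels which differ from those of $\nu$ by at most $t_y$ in total variation on the cubes containing $y$. With ${\rm osc}_x$ the oscillation in the cell $x$,
\begin{align}
|\nu f-\nu'f|&\le C\sum_{x,y}{\rm osc}_xf\,(1+|x-y|)^{-s}\,t_y,\label{comp}\\
|\Cov_\nu(f,f')|&\le C\sum_{x,y}{\rm osc}_xf\,(1+|x-y|)^{-s}\,{\rm osc}_yf'.\label{cov}
\end{align}
The second bound follows from the first by tilting $\nu$. In the first we have used an elementary fact: if $0\le\mathsf k\le C(1+|x|)^{-s}$ and $\sum\mathsf k<1$, then
\begin{equation}\label{renew}
\textstyle\sum_n\mathsf k^{*n}(x)\le C'(1+|x|)^{-s},
\end{equation}
because one of $n$ steps must have length at least $|x|/n$. To work on a product space, we define the kernels for a forbidden boundary condition by first deleting all clusters involved in a violation. A change at $y$ then affects at most the $3^d$ cells around $y$.

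Let us verify (\ref{DS}) for $V_0$. Let $\tau,\tau'$ differ only in those cells, and let $\Delta$ consist of the cells of $\Lambda$ within distance $r=L^{1/(2d)}$ of $y$. The ratio of the two laws of the configuration $X$ in $\Lambda\setminus\Delta$ is proportional to $\Xi^0_\Delta(\tau'\cup X)/\Xi^0_\Delta(\tau\cup X)$. By Lemmas \ref{mix}(a) and \ref{emu}, its logarithm varies with $X$ by at most $Cr^de^{-cr}$ plus an error which vanishes in the limit. We fix $L$ large and then go far enough in the limit. This gives
$$
k_\Lambda(x,y)\le\1_{|x-y|\le r}+L^{-d}
$$
for the $O(L^{d-1})$ cells $y$ near $\Lambda$, and $k_\Lambda=0$ for the others. Hence $\sum\mathsf k\le CL^{-1/2}\le1/4$.

The same argument applies to the mixture, and it applies when the activity is set to zero in some cells. By (\ref{comp}) and (\ref{cov}), the mean and variance of the particle number per unit volume in a large box therefore converge uniformly in the parameters. Let $P(u)$ be the pressure of $V_0$. By Lemma \ref{emu}, $P'-p'$ and $P''-p''$ tend to zero in the limit, uniformly in $t$ and $u$. We now fix all parameters so that, with $C_*=CZ/v+2$,
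\begin{equation}\label{P}
\begin{array}{ll}
P''\le C_*-1&\hbox{always,}\\
\alpha P''\le1/2&\hbox{if $\beta$ is close to $\beta_0$ or $|u|\ge4$,}\\
|P'-p_*'|\le2\eta/3&\hbox{if $\beta$ is close to $\beta_1$ and $u\ge-3$.}
\end{array}
\end{equation}
Also, $P''$ is bounded away from zero on compact sets of $u$, by Ginibre's lower bound on the compressibility of hard-core gases \cite{Gi}.

\subsection{Conclusion of the proof of Proposition \ref{pro1}}

By (\ref{poisson}) and (\ref{h}), the Boltzmann weight of $V$ at activity $\lambda$ equals that of $V_0$ at activity $z$, multiplied by
$$
\prod_{i\in\Z^d}\exp\Big(hS_i+\frac\alpha{2\N}S_i^2\Big).
$$
We make a Hubbard--Stratonovich transformation with a \emph{bounded} field. Define $\varrho$ by
$$
e^{\alpha S^2/2\N}=e^{\varrho(S)}\int_Ie^{\phi S-\N\phi^2/2\alpha}\,d\phi .
$$
By (\ref{pack}), for small $\gamma$ the centre $\alpha S_i/\N$ of the Gaussian always lies in $[0,A-1]$, at distance at least $1$ from the ends of $I$. Hence $|\varrho'|,|\varrho''|\le e^{-c\N}$ at all attainable values.

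Let $\nu_\psi$ be the Gibbs measure with potential $V_0$, activity $z\exp(K\psi(\gamma x)/m)$ and the extra weight $\prod_ie^{\varrho(S_i)}$. In a cube of $L^d$ cells its kernel is within $O(\gamma)$ of a homogeneous kernel of $V_0$. A distant cell $y$ influences the cube around $x$ only through $\varrho$, by at most $Ce^{-c\N}J(\gamma(x-y))\le o(1)|x-y|^{-s}$, where $o(1)$ now refers to $\gamma\to0$. So (\ref{DS}) holds. Thus $\nu_\psi$ is unique and satisfies (\ref{comp}) and (\ref{cov}), uniformly in $\psi$, $\beta$ and small $\gamma$. In particular $\sigma_i$ is continuous in $\beta$, uniformly in $\psi$.

Given $\omega$, draw independent spins $\phi_i\in I$ with densities proportional to $e^{\phi_iS_i-\N\phi_i^2/2\alpha}$. The law of $\omega$ is Gibbs for $V$ if and only if the conditional law of $\omega$ given $\phi$ is $\nu_{\phi+h}$. Changing finitely many $\psi_i$ to $\psi_i'$ tilts $\nu_\psi$ by $\exp\sum(\psi_i'-\psi_i)S_i$. So Bayes' formula gives (a), also when $h$ depends on the site, and
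\begin{equation}\label{hess}
\partial_j\sigma_i=\Cov_{\nu_\psi}(S_i,S_j).
\end{equation}

Write (\ref{hess}) as a sum over pairs of cells. By (\ref{cov}), the pairs at distance greater than $R$ contribute at most
$$
C\N\sum_{|y|>R}|y|^{-s}J(i-j-\gamma y)\le C\N\,(R^{d-s}+\gamma^{s-d})\,J(i-j),
$$
as one sees by separating $\gamma|y|\le|i-j|/2$ from the rest. For pairs within distance $R$, near a point $x$, the weights $K(\gamma\,\cdot-i)$ and $K(\gamma\,\cdot-j)$ are constant up to factors $1+O(\gamma R)$. By (\ref{comp}), their covariances differ by $o(1)$ from those of the homogeneous gas at $u=K\psi(\gamma x)$. Letting $\gamma\to0$ and then $R\to\infty$, we obtain
$$
\N^{-1}\partial_j\sigma_i=\int K(x-i)K(x-j)\,P''(K\psi(x))\,dx+o(1)\,J(i-j),
$$
uniformly in $i,j,\psi,\beta$. In the same way $\N^{-1}\sigma_i=\int K(x-i)P'(K\psi(x))\,dx+o(1)$. Since $\int K(x-i)K(x-j)\,dx=J(i-j)$, statements (b), (c) and (d) follow from (\ref{P}) and the positivity of $P''$. \hfill$\Box$

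\section{Proof of Theorem \ref{teo1}}

We now study the spin system (\ref{W}). Distances in $\Z^d$ are in the sup norm, $\Lambda_r$ is the ball of radius $r$ around $0$, and $\pi_\Lambda(\cdot|\phi)$ denotes the Gibbs kernel. By Proposition \ref{pro1}(b), the kernels satisfy the FKG inequality and increase with the boundary condition and with $h$. So there are a maximal and a minimal Gibbs measure, both translation invariant. When they coincide we write $\av\cdot$ for the expectation and $G(x)=\Cov(\phi_0,\phi_x)\ge0$. We shall often use the following consequence of FKG (cf.\ \cite{Ne}): if $|\partial_xF|\le l_x$ and $F'$ is increasing, then
\begin{equation}\label{newman}
|\Cov(F,F')|\le\sum_xl_x\Cov(\phi_x,F').
\end{equation}
In Subsections 4.1, 4.2 and 4.4 the constants may depend on all the parameters of $V$.

\subsection{A finite-size criterion}

Let $f_r(\phi)=\pi_{\Lambda_r}(\phi_0|\phi)$ and $\Omega(r)=\sup f_r-\inf f_r$.

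\begin{defi}[Regularity]
A point $(\beta,h)$ is regular if there are $r\ge0$ and numbers $l_y=O(J(y))$ with $\sum l_y<1$, such that $\partial_yf_r\le l_y$ for all $y$, at all inverse temperatures close to $\beta$ and all site-dependent fields uniformly close to $h$.
\end{defi}

The regular points form an open set. Put $J(y,\Lambda)=\sum_{x\in\Lambda}J(y-x)$. For $y\notin\Lambda_r$, the derivative $\partial_yf_r$ is the covariance of $\phi_0$ and $\partial_yW$ under $\pi_{\Lambda_r}$, so
\begin{equation}\label{lip}
0\le\partial_yf_r\le CJ(y,\Lambda_r).
\end{equation}
Conditioning the covariance for $f_{2r}$ on the spins outside $\Lambda_r$ gives the better bound $\partial_yf_{2r}\le C[\Omega(r)J(y,\Lambda_{2r})+J(y,\Lambda_r)]$. Its sum over $y\notin\Lambda_{2r}$ is at most $C(r^{d-1}\Omega(r)+r^{2d-s})$. Since $\Omega(r)$ is continuous in the parameters,
\begin{equation}\label{crit}
\liminf_{r\to\infty}r^{d-1}\Omega(r)=0\quad\Longrightarrow\quad(\beta,h)\hbox{ is regular.}
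\end{equation}

\begin{lem}\label{reg}
A regular point is a one-phase point. At such a point, for increasing $F$ with $\sum_y\|\partial_yF\|_\infty<\infty$,
\begin{equation}\label{resp}
\partial_h\av F\le C\sum_x\Cov(F,\phi_x),\qquad G(j)\le C\Cov(S_0,S_j),
\end{equation}
where $C$ does not depend on the point.
\end{lem}

\begin{proof}
The difference $\Delta_x$ of the means of $\phi_x$ in the maximal and minimal measures is bounded and satisfies $\Delta_x\le\sum_yl_y\Delta_{x+y}$. So it vanishes, which gives uniqueness. For $x\notin\Lambda_r$ we have $G(x)=\Cov(f_r,\phi_x)\le\sum_yl_yG(x-y)$, so $G=O(|x|^{-s})$ by (\ref{renew}). Both arguments hold uniformly for site-dependent fields close to $h$.

For functions of the particles, decompose the covariance by conditioning on $\phi$. Apply (\ref{cov}) to the conditional covariance and (\ref{newman}) to the conditional means, whose derivatives are again bounded by (\ref{cov}). For the functions $c(0)$ and $c(x)$ this gives $\Gamma(x)=O(|x|^{-s})$.

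Raising $h$ on a finite set and letting the set grow gives $\partial_h\av F=\sum_j\Cov(F,S_j)$, by dominated convergence. For the density this reads $\chi=\rho+\int\Gamma$. For a function of the spins we have $\Cov(F,S_j)=\Cov(F,\sigma_j)$, and (\ref{newman}) gives the first bound in (\ref{resp}). Finally, by (\ref{hess}) and Proposition \ref{pro1}(b), $\Cov(S_0,S_j)\ge\Cov(\sigma_0,\sigma_j)\ge cG(j)$.
\end{proof}

\subsection{Bounded moments imply regularity}

The next lemma plays the role of Simon's inequality. It weighs the cost of a boundary condition against the response to a bulk field, in the spirit of the argument of Aizenman and Peled \cite{AP} for the random field Ising model. Put $k'=0$ if $d=2$ and $k'=k$ if $d\ge3$.

\begin{lem}\label{open}
Let $\beta_n\to\beta$. Suppose that for all $n$ and all $h'$ in a fixed neighbourhood of $h$ the point $(\beta_n,h')$ is regular and satisfies $\sum_x(1+|x|)^{k'}G(x)\le C$. Then $(\beta,h)$ is regular.
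\end{lem}

\begin{proof}
By (\ref{resp}), the mean spin at $\beta_n$ is Lipschitz in $h'$, uniformly in $n$. Now $\partial_h\partial_iW\ge c$, and $\partial_iW$ is uniformly continuous in $\beta$. So every Gibbs measure at $(\beta,h')$ lies stochastically between those at $(\beta_n,h'\pm o(1))$. Hence it is unique, it is the limit of those at $(\beta_n,h')$, and it inherits the Lipschitz bound and the moment bound. We write $\av\cdot_{h'}$ for it, and $\bar\phi=\av{\phi_0}_h$.

Couple $\phi^+\ge\phi$, where $\phi^+$ has the law $\pi_{\Lambda_{4L}}$ with maximal boundary condition and $\phi$ has the law $\av\cdot_h$. Let $Q$ be the law of the configuration which equals $\phi$ outside $\Lambda_{2L}$ and is drawn from $\pi_{\Lambda_{2L}}(\cdot|\phi^+)$ inside. We have $\E(\phi_y^+-\phi_y)\le\Omega(L)$ for $y\in\Lambda_{3L}$. By convexity, the relative entropy of $Q$ with respect to $\av\cdot_h$ is therefore at most
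$$
C\sum_{y\notin\Lambda_{2L}}J(y,\Lambda_{2L})\,\E(\phi^+_y-\phi_y)\le C\big(L^{d-1}\Omega(L)+L^{2d-s}\big).
$$
For $r\le L/2$, let $f_{r,x}$ be the translate of $f_r$ to $x$, and let $X=\sum_{x\in\Lambda_L}(f_{r,x}-\bar\phi)$. For $x\in\Lambda_L$ we have $\E f_{r,x}(\phi^+)=\E\phi^+_x\ge\sup f_{5L}$. By (\ref{lip}), passing to $Q$ changes this mean by at most $Cr^dL^{d-s}$. The entropy inequality gives, for $\theta>0$,
\begin{equation}\label{ent}
\sup f_{5L}-\bar\phi\le Cr^dL^{d-s}+\frac{C\big(L^{d-1}\Omega(L)+L^{2d-s}\big)+\log\av{e^{\theta X}}_h}{\theta|\Lambda_L|}.
\end{equation}
The same holds for $\bar\phi-\inf f_{5L}$ with $-X$ in place of $X$. All estimates below hold for both signs, so they bound $\Omega(5L)$.

{\it The case $d=2$.} If $F>0$ is increasing, the conditional Jensen and FKG inequalities give $\av{e^{\theta f_{r,x}}F}\le\av{e^{\theta\phi_x}F}$. Replacing one term of $X$ at a time, we get
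$$
\av{e^{\theta X}}_h\le\big\langle e^{\theta\sum_{x\in\Lambda_L}(\phi_x-\bar\phi)}\big\rangle_h\le e^{C\theta^2L^2}.
$$
The last bound holds for small $\theta$ because the tilted measure is dominated by $\av\cdot_{h+C\theta}$, and for the other $\theta$ because the spins are bounded. Take $\theta=T/L$ with $T$ a large constant. Then (\ref{ent}) gives $5L\,\Omega(5L)\le\frac12L\,\Omega(L)+C$. So $L\,\Omega(L)$ is bounded along the powers of $5$.

Conditional FKG also gives $\Cov(f_{r,0},f_{r,x})\le G(x)$. Hence
$$
\Var(X/L)\le C\sum_x\min\big(G(x),\Omega(r)^2\big),
$$
which tends to $0$ as $r\to\infty$, uniformly in $L$. The exponential moments of $X/L$ are bounded uniformly in $r$ and $L$. So for any $T$ we can fix $r$ such that $\log\av{e^{\pm TX/L}}_h\le1$ for all $L$. Now (\ref{ent}) gives $\limsup L\,\Omega(L)\le C/T$ along the powers of $5$. As $T$ is arbitrary, (\ref{crit}) applies.

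{\it The case $d\ge3$.} Take $r=\lfloor L^{1/(2d+1)}\rfloor$, $h'=h+r^{-d}$ and $\theta=cr^{-2d}$. By (\ref{lip}), $0\le\partial_yX\le Cr^d$. So, for $c$ small, Holley's criterion shows that the measure tilted by $e^{\theta X}$ is dominated by $\av\cdot_{h'}$. Thus
$$
\log\av{e^{\theta X}}_h\le\theta|\Lambda_L|\,\av F_{h'},\qquad F=(f_r-\bar\phi)_+ .
$$
By (\ref{newman}),
$$
\av F_h^2\le\Var f_r=\Cov(f_r,\phi_0)\le C\sum_{y\notin\Lambda_r}G(y)\le Cr^{-k}.
$$
Apply (\ref{resp}) at $\beta_n$ to the fixed function $F$. The terms $x\in\Lambda_{4r}$ contribute at most $Cr^d\av F$. By (\ref{newman}) and (\ref{lip}) the others contribute at most $C(r^{d-k}+r^{2d-s})\le Cr^{d-k}$. Gronwall's inequality on $[h,h']$, followed by $n\to\infty$, gives $\av F_{h'}\le Cr^{-k/2}$. So (\ref{ent}) becomes
$$
\Omega(5L)\le CL^{-1/(2d+1)}\,\Omega(L)+CL^{-k/(4d+2)}+CL^{d+1-s}.
$$
Since $k/(4d+2)>d-1$ and $s>2d$, we get $L^{d-1}\Omega(L)\to0$ along the powers of $5$, and (\ref{crit}) applies.
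\end{proof}

\subsection{Coexistence at low temperature}

\begin{lem}\label{coex}
If $\eta$ is small and $\N$ is large, then for every $\beta$ close to $\beta_1$ the spin system has several Gibbs measures at some $h$ with $|h-h_*|\le\sqrt\eta$.
\end{lem}

There is no symmetry with which to remove a contour. Instead we cut independent copies of the state along their large contours and cover space with pieces of a single phase, as in Matheron's dead leaves model. The entropy is controlled by Shearer's inequality \cite{CGFS}: if a random set of indices is independent of a finite family of variables and contains each index with probability $q$, then the mean entropy of the subfamily is at least $q$ times that of the whole family.

\medskip
\begin{proof}
The constants in this proof do not depend on $\eta$, $\N$, or the integer $L$ below.

{\it Step 1: the free energy.} Put
$$
e(\phi)=\int_{[0,1]^d}\Big[U(K\phi(x))+\frac1{2\epsilon}\sum_jK(x-j)\big(\phi_j-K\phi(x)\big)^2\Big]dx ,
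$$
and let $e_i$ be its translates. Formally $\sum_ie_i=\sum_i\phi_i^2/2\epsilon-\int p_*(h_*+K\phi)$. Let $\theta_i=\pm$ be the sign of $\phi_i-(a_++a_-)/2$, and put $\|\phi\|^2=\sum_jJ(j)\phi_j^2$. Since the zeros of $U$ are non-degenerate, for $a=a_\pm$ we have
\begin{equation}\label{quad}
c\|\phi-a_{\theta_0}\|^2\le e(\phi)\le C\|\phi-a\|^2,\qquad
|\partial_je|\le CJ(j)\big(|\phi_j-a|+\|\phi-a\|\big).
\end{equation}
Let $\tilde W=-W/\N-\sum_ie_i$ and $\tilde e(\phi)=\int_0^1\phi_0\,\partial_0\tilde W(t\phi)\,dt$. By Proposition \ref{pro1}(b) and (d), $|\tilde e|\le C\sqrt\eta$, and changing $\phi$ outside $\Lambda_n$ changes $\tilde e$ by at most $Cn^{d-s}$. The logarithm of the density of $\pi_\Lambda$ is $-\N\sum_{i\in\Lambda}(e_i+\tilde e_i)$, up to a constant and a uniform error $o(|\Lambda|)$. By the variational principle \cite[Chapter 15]{Ge}, translation invariant Gibbs measures therefore minimize
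\begin{equation}\label{free}
\N\,\E(e+\tilde e)-\mathcal S
\end{equation}
among translation invariant measures. Here $\mathcal S\le0$ is the entropy per site with respect to normalized Lebesgue measure on $I$.

Compare with product measures concentrated near $a_+$ or $a_-$. This gives $\E e\le C\sqrt\eta$ for large $\N$. By Proposition \ref{pro1}(d), $\E\tilde e$ equals $-(h-h_*)\,\E\int_{[0,1]^d}p_*'(h_*+K\phi)$ up to a constant and an error $O(\eta)$. So the same comparison shows that $\PP(\theta_0=\pm)$ is close to $1$ at $h=h_*\pm\sqrt\eta$. Suppose that the lemma is false. Then the Gibbs measure depends continuously on $h$, and we fix $h$ such that $\PP(\theta_0=+)=1/2$.

{\it Step 2: contours.} Let $R_0$ be a large even integer. Call a site bad if it has a nearest neighbour of opposite sign. Join bad sites at distance at most $R_0^2$, and call the connected components contours. Let $\mathcal B_L$ be the union of the contours of diameter at least $L$, and put $b_L=\PP(0\in\mathcal B_L)$.

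The sign-changing edges of a finite contour meet every plaquette an even number of times. So they form the edge boundary of a set, which can be taken inside the bounding box of the contour because $d\ge2$. Flip the signs in these sets for all contours of diameter less than $L$, and call the result $\vartheta$. Its bad set is $\mathcal B_L$. The $R_0^2/2$-neighbourhood of a large contour is connected, avoids the small contours and does not fit in their boxes, so $\vartheta=\theta$ there. Also
\begin{equation}\label{signs}
\PP(\vartheta_0\ne\vartheta_j)\le d|j|\,b_L,\qquad
\PP(\vartheta_0\ne\theta_0)\le\sum_{1\le l<L}(2l+1)^db_l .
\end{equation}
We prove by induction on $L\ge1$ that
\begin{equation}\label{peierls}
b_L\le e^{-c\N L}.
\end{equation}
By the induction hypothesis the sum in (\ref{signs}) is as small as we wish when $\N$ is large. In particular $q_\pm=\PP(\vartheta_0=\pm)\ge1/4$.

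{\it Step 3: cutting out the large contours.} Let $D_n$ be the $nR_0$-neighbourhood of $\mathcal B_L$ and let $E_n=\E[e;\,0\in D_n]$. By (\ref{quad}), $cb_L\le E_n\le C(nR_0)^db_L$ for $n\ge1$. Fix $n\le R_0/2-1$, and put $D=D_n$ and $R=nR_0$. Let $\phi^\pm$ be equal to $\phi$ on $\{\vartheta=\pm\}\setminus D$ and to $a_\pm$ elsewhere. We claim that
\begin{equation}\label{cut}
\E\,e(\phi^{\vartheta_0})-\E\,e(\phi)\le-E_n+C(E_{n+1}-E_{n-1})+CR^dR_0^{d-s}b_L .
\end{equation}
Suppose that $|j|\le R_0$ and that exactly one of $0,j$ lies in $D$. Then both lie in $D_{n+1}\setminus D_{n-1}$, and $\theta_0=\vartheta_0=\vartheta_j=\theta_j$. If $0\in D$, bound $e(\phi^{\vartheta_0})$ by the upper bound on $e$ in (\ref{quad}). If $0\notin D$, bound the difference using the derivative estimate in (\ref{quad}). In both cases such a $j$ contributes at most $CJ(j)(e_0+e_j)$, and no other $j$ with $|j|\le R_0$ contributes. A site with $|j|>R_0$ contributes at most $CJ(j)$, and only on an event of probability at most $C(R^d+|j|)b_L$. This proves (\ref{cut}).

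If the middle term of (\ref{cut}) exceeded $E_n/2$ for all $n\le n_1$, then $E_n$ would grow exponentially up to $n_1$. By the bounds on $E_n$, this forces $n_1\le C\log R_0$. So we can choose $n\le C\log R_0$ for which that term is at most $E_n/2$. Since $s>2d$, for large $R_0$ the right side of (\ref{cut}) is then at most $-c_1b_L$, with $c_1>0$ independent of $R_0$.

{\it Step 4: two trial states.} Take independent copies $\phi^{(1)},\phi^{(2)},\dots$ of $\phi$. Let $n_i$ be the first index $n$ with $\vartheta^{(n)}_i=+$, and put $\psi^+_i=\phi_i^{(n_i),+}$. Define $\psi^-$ symmetrically. The copy $\phi^{(n_0)}$ has the law of $\phi$ given $\vartheta_0=+$.

The configurations $\psi^+$ and $\phi^{(n_0),+}$ can differ at $j$ only if $n_j\ne n_0$, which has probability at most $C|j|b_L$. On this event the earlier of the two copies has $\vartheta_0\ne\vartheta_j$, so its modified value at $j$ is exactly $a_+$ if $|j|\le R_0$. The later copy is fresh, apart from a conditioning of probability at least $1/4$. The mean distance of its modified value at $j$ from $a_+$ is thus at most $\iota=C\sqrt{\E e}+C\,\PP(\vartheta_0\ne\theta_0)$. Hence
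$$
\E\,e(\psi^+)\le\E\,e(\phi^{(n_0),+})+C(\iota+R_0^{d+1-s})\,b_L .
$$
For $l\ge R$, the configurations $\psi^+$ and $\phi^{(n_0)}$ agree in $\Lambda_l$ unless one of the first $n_0$ copies has a large contour meeting $\Lambda_{2l}$. This has probability at most $Cl^db_L$. Summing over dyadic scales,
$$
|\E\,\tilde e(\psi^+)-\E\,\tilde e(\phi^{(n_0)})|\le C(\sqrt\eta\,l^d+l^{2d-s})\,b_L .
$$
To make the entropy finite, add to $\psi^+_i$ an independent uniform noise of small fixed width whenever $i\in D^{(n_i)}$. This does not affect the last bound, and it changes $\E e$ by at most $CR^db_L$ times the width. We choose $R_0$, then $l$ and the width, then $\eta$, and last $\N$. Together with Step 3 this gives
\begin{equation}\label{energy}
\sum_\pm q_\pm\,\E(e+\tilde e)(\psi^\pm)\le\E(e+\tilde e)(\phi)-\tfrac12c_1b_L .
\end{equation}

{\it Step 5: entropy.} Fix a large box $\Lambda$, write $H$ for entropy, and let $Y$ be the restriction of $(\vartheta,D)$ to $\Lambda$. Conditioning on the $Y^{(n)}$ of all copies lowers the entropy and keeps the copies independent. A site with $\vartheta^{(n)}_i=+$ is used in $\psi^+$ with probability $q_-^{n-1}$, independently of the $n$th copy. Shearer's inequality, summed over $n$, gives
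$$
H(\psi^+_\Lambda)\ge q_+^{-1}H\big(\phi_{\Lambda\cap\{\vartheta=+\}\setminus D}\,\big|\,Y\big)-Cb_L|\Lambda| ,
$$
where the last term accounts for the noise. Add the analogous bound for $\psi^-$. By subadditivity, and because the spins in $D$ have non-positive entropy,
$$
\sum_\pm q_\pm H(\psi^\pm_\Lambda)\ge H(\phi_\Lambda|Y)-Cb_L|\Lambda|\ge H(\phi_\Lambda)-H(Y)-Cb_L|\Lambda| .
$$
Up to boundary terms, $Y$ is determined by one marked site in each large contour and by a bounded number of bits for each site of $\mathcal B_L$. The marked sites have density at most $\min(1,R_0^2/L)\,b_L$. Hence
$$
\sum_\pm q_\pm\,\mathcal S(\psi^\pm)\ge\mathcal S(\phi)-Cb_L\Big(1+\frac1L\log\frac1{b_L}\Big).
$$
The law of $\phi$ minimizes (\ref{free}). Comparing with (\ref{energy}), either $b_L=0$ or $c_1\N/2\le C(1+L^{-1}\log(1/b_L))$. For large $\N$ this is (\ref{peierls}).

Letting $L\to\infty$ in (\ref{signs}), we conclude that $\PP(\theta_0\ne\theta_j)\le1/4$ for all $j$. But a unique Gibbs measure is mixing, so this probability tends to $1/2$. This contradiction proves the lemma.
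\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{teo1}}

Fix $\eta$ as in Lemma \ref{coex}, and with it $V_0$. The small-activity threshold of Subsection 2.1 is uniform in $\gamma$. So we can choose $h_0<-A-4$ such that all points with $h\le h_0$ are one-phase points. Then we fix $\gamma$ small.

Points with $\beta=\beta_0$, or $h>5$, or $h<-A-4$ are regular. Indeed, Proposition \ref{pro1}(c) and the Brascamp--Lieb variance bound for a single spin give
$$
\partial_yf_0\le\frac{\frac23J(y)}{1-\frac23J(0)}\qquad(y\ne0),
$$
and the sum of these bounds is at most $2/3$ by (\ref{poisson}). We put $\lambda_1=ze^{11/(2m)}$, which corresponds to a value $h\in(5,6)$.

By Lemma \ref{coex}, for $\beta$ close to $\beta_1$ there is an $h$ at which the maximal and minimal spin measures differ. By Proposition \ref{pro1}(a) and (b) they yield two periodic Gibbs measures of the particles with different densities. The density of a periodic Gibbs measure is a subgradient of the pressure as a function of $\log\lambda$. This proves (iii).

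The non-regular points of $[\beta_0,\beta_1]\times[h_0,6]$ thus form a non-empty compact set. Let $(\beta_c,h_c)$ be one with the smallest $\beta$, and let $\lambda_c$ be its activity. Then $\beta_0<\beta_c<\beta_1$ and $-A-4\le h_c\le5$. Statement (i) follows from Lemma \ref{reg}.

By Lemma \ref{open}, the supremum of $\sum_x(1+|x|)^{k'}G(x)$ over any neighbourhood of $h_c$ tends to infinity as $\beta\uparrow\beta_c$. So there are $h(\beta)\to h_c$ along which this sum diverges. By (\ref{resp}),
$$
cG(j)\le\Cov(S_0,S_j)=\frac\N{m^2}\Big[\rho\,J(j)+\int J(j-\gamma x)\,\Gamma(x)\,dx\Big].
$$
If $d=2$, summing over $j$ gives $c\sum_jG(j)\le\N m^{-2}\chi$, so $\chi\to\infty$. In every dimension, since $s>k+d$, we obtain $\int(1+|x|)^k|\Gamma|\to\infty$.

It remains to deduce that $\xi_k\to\infty$. This is immediate along any sequence on which $\int|\Gamma|$ stays bounded. Along a sequence on which $\int|\Gamma|\to\infty$, any fixed ball carries a vanishing fraction of this integral, because $\Gamma$ is uniformly bounded, and again $\xi_k\to\infty$. This proves (ii). \hfill$\Box$

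\section{Comparison with recent results and concluding remarks}

The bounds of \cite{PY,MP,GJ} guarantee a one-phase region for large classes of potentials, but they do not describe its boundary. Theorem \ref{teo1} concerns particular potentials, and for these it follows the one-phase region from the Mayer disk up to a critical point. The first-order transitions of \cite{LMP,HJLP,DR} require many-body forces or a fixed grid. Those of \cite{OA} hold for radial pair potentials, with tails only known to be barely integrable. Part (iii) gives a density jump for radial pair potentials with any sufficiently fast power decay. Parts (i) and (ii) have no counterpart in those works.

Several things are not proved here.
\begin{itemize}
\item The potential has narrow wells and fine oscillations, and we control it only in the rectangle $[\beta_0,\beta_1]\times(0,\lambda_1]$. The Lennard-Jones gas remains out of reach.
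\item For $d\ge3$ we obtain the divergence of a correlation length of high order, but not of the compressibility. The obstacle is the surface term $L^{d-1}\Omega(L)$ in (\ref{ent}).
\item We do not show that the line of density jumps extends all the way to $(\beta_c,\lambda_c)$, nor that the density is continuous at that point, and we determine no critical exponent.
\end{itemize}

Subsection 3.3 and Section 4 use only a few properties of $V_0$: the mixing condition (\ref{DS}), the density bound (\ref{pack}), and the information (\ref{P}) on its pressure. They apply to any other reference gas with these properties. To treat hard spheres with a van der Waals attraction, one would need to allow rare dense regions in which (\ref{DS}) is not available, and to have accurate rigorous bounds on the hard-sphere equation of state.

\end{document}
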